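\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
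\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HH}{\mathrm{HH}}

\title{Curves over $p$-adic fields and their nilpotent fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective curve of genus $g\geq 2$ with potentially good reduction over a finite extension $K$ of $\Q_p$. We prove that $X$ is determined, among all curves over $K$, by the outer Galois action on a single nilpotent quotient of its pro-$p$ fundamental group. This is a finite-dimensional version of Mochizuki's anabelian theorem. We also find a nilpotency class $n(g)$, independent of $p$, $K$ and $X$, at which the $\Q_p$-Lie algebra determines $X$ up to finitely many possibilities. When $X$ has arbitrary reduction, both statements hold among curves of bounded stable discriminant. The main new input is a monodromy theorem valid for every non-isotrivial family of complex curves.
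\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results on nilpotent fundamental groups}

Let $p$ be a prime and let $K$ be a finite extension of $\Q_p$, with absolute Galois group $G_K$. A \emph{curve} will be smooth, projective, geometrically connected and of genus at least $2$. For a curve $X$ over $K$, let $\Delta_X$ be the maximal pro-$p$ quotient of $\pi_1(X_{\overline K})$, let $C^1\supseteq C^2\supseteq\cdots$ be its lower central series, and put
\[
 \Delta_{X,n}=\Delta_X/C^{n+1},\qquad \fp_n(X)=\Lie(\Delta_{X,n}).
\]
Thus $\Delta_{X,1}$ is the Tate module of the Jacobian, and $\fp_n(X)$ is a finite-dimensional nilpotent Lie algebra over $\Q_p$. On each of these objects $G_K$ acts up to inner automorphisms. We call an isomorphism \emph{outer equivariant} if it commutes with each element of $G_K$ up to an inner automorphism.

Mochizuki \cite{Mo} proved that the outer action on $\Delta_X$ determines $X$. The action on $\Delta_{X,1}$, on the other hand, can be shared by uncountably many curves (\S\ref{subsec: failure}). This raises the question of whether finitely many steps of the lower central series are enough. Our main result answers it for curves with potentially good reduction.

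\begin{thm}\label{thm: exact}
Let $X$ be a curve over $K$ with potentially good reduction. There is an integer $n$ such that every curve $Y$ over $K$ admitting an outer equivariant isomorphism $\Delta_{X,n}\cong\Delta_{Y,n}$ is isomorphic to $X$ over $K$.
\end{thm}

If a finite ambiguity is allowed, the integral structure can be discarded and the nilpotency class depends only on the genus.

\begin{thm}\label{thm: uniform}
For every $g\geq2$ there is an integer $n(g)$ with the following property. Let $p$ be any prime, $K/\Q_p$ any finite extension, and $X$ a curve of genus $g$ over $K$ with potentially good reduction. Then, up to isomorphism, only finitely many curves $Y$ over $K$ admit an outer equivariant isomorphism $\fp_{n(g)}(X)\cong\fp_{n(g)}(Y)$.
\end{thm}

There is also a version for arbitrary reduction. Let $\delta(Y)$ be the \emph{stable discriminant} of $Y$, namely the sum of the thicknesses of the nodes of its stable model over $\cO_{\overline K}$, for the valuation with $v(p)=1$. It vanishes exactly when $Y$ has potentially good reduction.

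\begin{thm}\label{thm: general}
The integer $n(g)$ can be chosen so that the following holds for every $K$, every curve $X$ of genus $g$ over $K$, and every $\delta\geq0$.
\begin{enumerate}
\item Up to isomorphism, only finitely many curves $Y$ over $K$ with $\delta(Y)\leq\delta$ admit an outer equivariant isomorphism $\fp_{n(g)}(X)\cong\fp_{n(g)}(Y)$.
\item There is an integer $n$ such that every curve $Y$ over $K$ with $\delta(Y)\leq\delta$ admitting an outer equivariant isomorphism $\Delta_{X,n}\cong\Delta_{Y,n}$ is isomorphic to $X$.
\end{enumerate}
\end{thm}

\begin{rmk}
Truncated forms of Grothendieck's anabelian conjecture are known for the \emph{derived} series; see \cite[Theorem A$'$]{Mo} and \cite{Ya}. Beyond the first step those quotients are infinite-dimensional. Over $\C$, the theorem of Hain and Pulte \cite{Ha,Pu} is a Torelli theorem for a nilpotent quotient. We are not aware of an earlier result of this kind for projective curves over $p$-adic fields. Mochizuki's theorem and compactness show that two \emph{given} curves are separated at some finite level. The difficulty is to treat all $Y$ at once, especially those that are $p$-adically close to $X$.
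\end{rmk}

\begin{rmk}
Our proof does not give an explicit value of $n(g)$, and the integer $n$ in Theorem~\ref{thm: exact} may depend on $X$. We have not been able to remove the bound on $\delta(Y)$ from Theorem~\ref{thm: general}.
\end{rmk}

\subsection{The theorems of Mochizuki and Duan}

Two arithmetic results reduce everything to Theorem~\ref{thm: general}(1). The first removes the finite ambiguity. Since $\Delta_X$ has trivial centre, the following is a special case of \cite[Theorem A]{Mo}.

\begin{thm}[Mochizuki]\label{thm: Mochizuki}
If $X$ and $Y$ are curves over $K$ and there is an outer equivariant isomorphism $\Delta_X\cong\Delta_Y$, then $X\cong Y$ over $K$.
\end{thm}

The second controls the reduction of $Y$. It refines the criterion of Andreatta--Iovita--Kim \cite{AIK} so that only the outer action is needed. For an associative algebra $A$, put $\HH_0(A)=A/[A,A]$, the quotient by the linear span of the commutators.

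\begin{thm}[Duan, {\cite[Theorem 1.10]{Du}}]\label{thm: Duan}
Let $Y$ be a curve over $K$ with a strictly semistable model and a rational base point. Let $I$ be the augmentation ideal of $\Z_p[\![\Delta_Y]\!]$. Then $Y$ has good reduction if and only if $\HH_0(\Z_p[\![\Delta_Y]\!]/I^5)[\frac1p]$ is crystalline.
\end{thm}

\subsection{Nilpotent monodromy}

The geometric input concerns a family of curves $\cC\to B$ over a smooth connected complex variety. Let $\pi$ be the fundamental group of a fibre and let $\fp_n(\pi)$ be the rational Malcev Lie algebra of $\pi/C^{n+1}$. Let $M_n$ be the Zariski closure of the monodromy in the algebraic group $\Out(\fp_n(\pi))$. The kernel $U_n$ of $M_n\to M_1$ is unipotent.

\begin{thm}\label{thm: monodromy}
If $\cC\to B$ is not isotrivial, then the derived length of $U_n$ is unbounded as $n\to\infty$.
\end{thm}

No genericity is assumed. The theorem applies to complete families, which have no degenerate fibres to exploit, and to Shimura and Teichm\"uller curves.

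\subsection{Outline of the proofs}

If the derived length in Theorem~\ref{thm: monodromy} were bounded, an $\ell$-adic argument would show that the abelian covers of $\cC$ of $\ell$-power degree contribute no new simple factors to the monodromy on $H^1$. The singular values of their Higgs fields would then lie in a fixed finite set. We rule this out by letting the character of the cover tend to $1$.

For Theorem~\ref{thm: general}(1) we follow the method of Lawrence--Venkatesh \cite{LV}, in the local form used by Betts--Stix \cite{BS}. Nearby curves with isomorphic Galois representations have Hodge filtrations in one orbit of a Frobenius centralizer. In our situation the relevant part of the centralizer has dimension at most $4g^2$, whatever the value of $n$. Infinitely many such curves would therefore give a formal arc in moduli along which the periods up to level $n$ lie in small orbits. If this happened for every $n$, an ultraproduct would produce a single complex arc with the same property at all levels. This contradicts Theorem~\ref{thm: monodromy}, by an argument of Ax--Schanuel type.

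\subsection*{Notation and conventions}
\begin{itemize}
\item For a group or Lie algebra, $C^k$ is the lower central series and $\gr^k=C^k/C^{k+1}$. For profinite groups we take closures. On a nilpotent Lie algebra we put $W_{-k}=C^k$, and we also write $W$ for the filtrations that this induces on tensor constructions and their subquotients.
\item Let $\fp$ be a finite-dimensional nilpotent Lie algebra in characteristic zero. Its inner automorphisms are the maps $\exp(\ad u)$. The algebraic group $\Out(\fp)$ has Lie algebra
\[
 \fo(\fp)=\Der(\fp)/\ad\fp .
\]
\item A \emph{formal arc} in a scheme $S$ over a field $k$ is a point of $S(k[\![t]\!])$.
\end{itemize}

\section{Nilpotent fundamental groups in families}

\subsection{Surface groups}

Let $\pi$ be the fundamental group of a closed surface of genus $g\geq2$. By Labute \cite{La}, each $\gr^k\pi$ is a free abelian group, and $\gr\pi$ is the Lie ring with generators $a_1,b_1,\dots,a_g,b_g$ and the single relation $\sum[a_i,b_i]=0$. If $\Delta$ is the pro-$\ell$ completion of $\pi$, then $\gr\Delta=\gr\pi\otimes\Z_\ell$ and $\Lie(\Delta/C^{n+1})=\fp_n(\pi)\otimes\Q_\ell$. The next two lemmas are well known.

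\begin{lem}\label{lem: centre}
For every field $k$, the Lie algebra $\gr\pi\otimes k$ has trivial centre.
\end{lem}

\begin{proof}
It embeds in its enveloping algebra $k\langle a_i,b_i\rangle/(\sum[a_i,b_i])$. By the diamond lemma, the words not containing $b_1a_1$ form a basis of this algebra. Multiplication by $a_2$ or $b_2$ on either side takes basis words to basis words. Hence a homogeneous element of degree $j\geq1$ that commutes with $a_2$ is a multiple of $a_2^j$, and one that also commutes with $b_2$ is zero.
\end{proof}

\begin{lem}\label{lem: inner}
An automorphism $\phi$ of $\Delta$ that is inner on $\fp_n(\pi)\otimes\Q_\ell$ for every $n$ is inner.
\end{lem}

\begin{proof}
The automorphism $\phi$ is trivial modulo $C^2$. Suppose that it is trivial modulo $C^{k+1}$, and write $\phi=\exp(\ad u)$ on $\fp_{k+1}(\pi)\otimes\Q_\ell$. A nonzero leading term of $u$ in degree less than $k$ would commute with $\gr^1$, contrary to Lemma~\ref{lem: centre}. So $u\in C^k$. Its class $\bar u\in\gr^k\Delta\otimes\Q_\ell$ satisfies
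\[
 [\bar u,\bar x]=\overline{\phi(x)x^{-1}}\in\gr^{k+1}\Delta\qquad(x\in\Delta).
\]
Lemma~\ref{lem: centre} over $\mathbb F_\ell$ now shows that $\bar u\in\gr^k\Delta$. After composing with an inner automorphism of $\Delta$, we may thus assume that $\phi$ is trivial modulo $C^{k+2}$. We conclude by induction, since the inner automorphisms form a closed subgroup of $\Aut(\Delta)$.
\end{proof}

\subsection{A chart on the moduli stack}\label{subsec: chart}

Fix $g\geq2$. Choose once and for all an affine scheme $\overline S$ of finite type over $\Z$ and an \'etale surjection $\overline S\to\overline{\mathcal M}_g$, such that the universal stable curve has a section through its smooth locus. Let $S\subseteq\overline S$ be the complement of the boundary divisor. It is affine and smooth of relative dimension $3g-3$ over $\Z$, and it carries a family of curves $q\colon\cC\to S$ with a section $b$. None of these choices involves $p$.

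\begin{prop}\label{prop: realizations}
For each $n\geq1$ there is a vector bundle $\cP_n$ on $S_\Q$, with an integrable connection, a horizontal Lie bracket and a filtration $F$ by subbundles, having the following properties.
\begin{enumerate}
\item On $S(\C)$, the horizontal sections form the local system $s\mapsto\fp_n(\pi_1(\cC_s,b_s))\otimes\C$. On each fibre, $W$ and $F$ define the usual mixed Hodge structure \cite{Ha}.
\item For every $p$, the \'etale $\Q_p$-local system $s\mapsto\fp_n(\cC_s)$ on $S_{\Q_p}^{\mathrm{an}}$ defined by the base points $b_s$ is de Rham. The functor $D_{\dR}$ takes it to $\cP_n^{\mathrm{an}}$, with its connection, bracket and filtration.
\end{enumerate}
\end{prop}

\begin{proof}
This collects known comparison results; we recall how they fit together. On $\cC_\Q$ there is a universal system $(\cW_n)$ of relatively unipotent connections, pointed along $b$ \cite[\S3]{CDPS}. It is characterized by three properties: $\cW_1$ is trivial; the kernel of $\cW_{n+1}\twoheadrightarrow\cW_n$ has the form $q^*\mathcal B_n$; and the connecting map $\mathcal B_n^\vee\to R^1q_{\dR*}\cW_n^\vee$ is an isomorphism. The universal property makes $\varprojlim b^*\cW_n$ a complete Hopf algebra, and $\cP_n$ is the image of its primitive part in $b^*\cW_{n+1}$. The same three properties characterize the Betti system and the \'etale system $(\mathbb E_n)$; see \cite[\S2]{Du} for the latter.

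The comparison between Betti and de Rham direct images identifies the Betti system with the horizontal sections of $(\cW_n)$. The stalks of $\mathbb E_n$ at classical points are de Rham \cite{Be}, so $\mathbb E_n$ is de Rham \cite{LZ}. By the relative comparison theorem \cite[Theorem 8.8]{Sc}, the system $D_{\dR}(\mathbb E_n)$ has the three properties, and so it is $(\cW_n^{\mathrm{an}})$. Finally, the algebraic Hodge filtration is constructed in \cite{Wo,NA}. It agrees with the filtration of $D_{\dR}$ at each classical point by the comparison theorem of \cite{Be}, hence everywhere.
\end{proof}

\subsection{Outer derivations}

To obtain a linear object on which inner automorphisms act trivially, we put
\[
 \cV_n=\fo(\cP_n).
\]
This is formed from $\cP_n$ by tensor operations, a kernel and a cokernel. Morphisms of mixed Hodge structures are strict, so $\cV_n$ is a vector bundle with an integrable connection, a horizontal filtration $W$, and a filtration $F$ by subbundles. Its complex fibres are mixed Hodge structures. For the same reason,
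\begin{equation}\label{eq: graded}
 \gr^W\cV_n=\fo(\gr\cP_n).
\end{equation}
Since $D_{\dR}$ is an exact tensor functor on de Rham local systems, it takes the local system $s\mapsto\fo(\fp_n(\cC_s))$ to $\cV_n^{\mathrm{an}}$.

\section{Nilpotent monodromy of families of curves}

In this section we prove Theorem~\ref{thm: monodromy}. Replacing $\cC\to B$ by $\cC\times_B\cC\to\cC$ does not change the groups $M_n$, so we may assume that the family has a section. Fix a prime $\ell$.

\subsection{Higgs fields near the trivial character}

Let $C$ be a compact Riemann surface of genus $g\geq2$ and let $\mu$ be a smooth Beltrami differential on it. For a unitary character $\chi$ of $\pi_1(C)$, with flat line bundle $L_\chi$, consider the pairing
\[
 Q_\chi\colon H^0(\Omega\otimes L_\chi)\times H^0(\Omega\otimes L_\chi^{-1})\to\C,\qquad
 Q_\chi(\omega,\omega')=\int_C(\mu\lrcorner\,\omega)\wedge\omega'.
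\]
Pairings of this kind were used to study Prym representations by Landesman--Litt \cite{LL}. We give both spaces their $L^2$-norms, so that the singular values of $Q_\chi$ are defined.

\begin{prop}\label{prop: singular values}
Suppose that $Q_1\neq0$. As $\chi$ runs over the characters of $\ell$-power order, the pairings $Q_\chi$ have infinitely many distinct singular values.
\end{prop}

\begin{proof}
For a nonzero $\beta\in H^0(\Omega)$, let $\chi_\beta$ be the character of the flat connection $d+\bar\beta-\beta$ on the trivial bundle. The two spaces paired by $Q_{\chi_\beta}$ are
\[
 E_\beta^\pm=\{\omega\text{ smooth of type }(1,0):\ \bar\partial\omega\pm\bar\beta\wedge\omega=0\}.
\]
They have dimension at least $g-1$ by Riemann--Roch. Let $\omega\in E_\beta^\pm$ and let $\omega_0$ be its orthogonal projection to $H^0(\Omega)$. Stokes' theorem gives $\int\bar\beta\wedge\omega=0$, so $\omega_0$ lies in the hyperplane $\beta^\perp\subset H^0(\Omega)$. The elliptic estimate for $\bar\partial$ gives
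\[
 \|\omega-\omega_0\|\leq c\,\|\beta\|\,\|\omega\|,
\]
where $c$ depends only on $C$. For small $\beta$ the projection $E_\beta^\pm\to\beta^\perp$ is therefore bijective. The integral defining $Q_\chi$ is continuous for the $L^2$-norm, so the singular values of $Q_{\chi_\beta}$ differ from those of $Q_1|_{\beta^\perp}$ by $O(\|\beta\|)$.

Suppose that the singular values in the statement lie in a finite set $\Lambda$. The map $\beta\mapsto\chi_\beta$ is the universal covering of the character torus, in which the characters of $\ell$-power order are dense. Given a unit vector $\alpha\in H^0(\Omega)$, we can thus find $\beta_j\to0$ with $\beta_j/\|\beta_j\|\to\alpha$ and with $\chi_{\beta_j}$ of $\ell$-power order. It follows that the singular values of $Q_1|_{\alpha^\perp}$ lie in $\Lambda$. They vary continuously with $\alpha$, so they are constant. In particular, $Q_1$ has the same rank on every hyperplane.

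This is impossible. Let $r\geq1$ be the rank of the symmetric form $Q_1$. If $r<g$, then its rank on a hyperplane is $r$ when the hyperplane does not contain the radical, and is less than $r$ when it does. If $r=g$, then $Q_1$ is nondegenerate on the $Q_1$-orthogonal of a vector $u\neq0$ exactly when $Q_1(u,u)\neq0$, and both cases occur because $g\geq2$.
\end{proof}

\subsection{Monodromy of abelian covers}

\begin{lem}\label{lem: square zero}
Let $\fg$ be a complex semisimple Lie algebra and let $\theta,\theta'\in\fg$, with $\theta$ nilpotent. There is a finite set containing the eigenvalues of $[\theta',\theta]$ in every finite-dimensional representation in which $\theta$ has square zero.
\end{lem}

\begin{proof}
Write $\fg=\bigoplus\fg_i$ with $\fg_i$ simple, and $\theta=\sum\theta_i$. It suffices to treat an irreducible representation $\bigotimes V_i$. By tensoring $V_i$ with vectors killed by the other $\theta_j$, we see that $\theta_i^2=0$ on $V_i$.

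If $\theta_i=0$, then the $i$-th component of $[\theta',\theta]$ is zero. Otherwise, complete $\theta_i$ to an $\mathfrak{sl}_2$-triple and choose positive roots for which its semisimple element $h$ is dominant. The highest weight $\lambda$ of $V_i$ satisfies $\lambda(h)\leq1$. Every fundamental weight is positive on $h$, because it is a combination of all the simple roots with positive coefficients. So there are only finitely many possibilities for $V_i$, and the lemma follows.
\end{proof}

The section embeds $\cC$ in its relative Jacobian. Pulling back multiplication by $\ell^a$ gives a family of curves $\cC_a\to B$, whose fibres have fundamental group
\[
 \pi_a=\ker\bigl(\pi\to H_1(\pi,\Z/\ell^a)\bigr).
\]
Let $G_a$ be the Zariski closure over $\Q$ of the monodromy on the first cohomology of a fibre of $\cC_a$. Its identity component $G_a^\circ$ is semisimple \cite[4.2.9]{De}, and there is a natural surjection $G_a\to G_0$.

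\begin{prop}\label{prop: Prym}
If $\cC\to B$ is not isotrivial, then $\dim G_a>\dim G_0$ for some $a$.
\end{prop}

\begin{proof}
By Torelli's theorem, the period map of $\cC\to B$ is not constant. Choose a tangent vector to $B$ on which its differential is nonzero. Let $C$ be the fibre at that point and let $\mu$ represent the Kodaira--Spencer class, so that $Q_1\neq0$. Let $C_a$ be the fibre of $\cC_a$, and let $\theta_a\in\End H^1(C_a,\C)$ be the Higgs field in the chosen direction. It maps $H^{1,0}$ to $H^{0,1}$ and kills $H^{0,1}$. Its complex conjugate $\bar\theta_a$ is its adjoint for the Hodge metric.

We have $\theta_a\in\Lie(G_a)_\C$. Indeed, by the theorem of the fixed part \cite[\S4.1]{De}, the $G_a^\circ$-invariants in any tensor construction form a constant variation of Hodge structure on a finite cover of $B$. They are therefore killed by $\theta_a$, and a reductive group is the stabilizer of its invariant tensors.

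Suppose that $\dim G_a=\dim G_0$ for all $a$. Then $\Lie(G_a)\to\Lie(G_0)$ is an isomorphism defined over $\Q$. It sends $\theta_a$ to $\theta_0$ and $\bar\theta_a$ to $\bar\theta_0$. Since $\theta_a^2=0$, Lemma~\ref{lem: square zero} shows that the eigenvalues of $[\bar\theta_a,\theta_a]$ lie in a finite set independent of $a$. On $H^{1,0}$ this operator is $\theta_a^*\theta_a$. Hence the singular values of all the $\theta_a$ lie in one finite set.

The Kodaira--Spencer class of $\cC_a$ is represented by the pullback of $\mu$. Under Serre duality, $\theta_a$ is therefore, up to sign, the form $\int_{C_a}(\mu\lrcorner\,\omega)\wedge\omega'$ on $H^0(C_a,\Omega)$. Decompose this space under the deck group. The form becomes the orthogonal sum of the $Q_\chi$ with $\chi^{\ell^a}=1$, except that both the pairings and the squared norms are multiplied by the degree of the cover. So every singular value of such a $Q_\chi$ is a singular value of $\theta_a$. This contradicts Proposition~\ref{prop: singular values}.
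\end{proof}

\subsection{Proof of Theorem~\ref{thm: monodromy}}

Suppose that every $U_n$ has derived length at most $k$. We will show that $\dim G_a=\dim G_0$ for all $a$, contrary to Proposition~\ref{prop: Prym}.

The section gives an action of $\pi_1(B)$ on $\pi$, and hence on its pro-$\ell$ completion $\Delta$. Let $\cG$ be the closure of the image in the profinite group $\Aut(\Delta)$, and let $\cN\subseteq\cG$ be the subgroup acting trivially on $\Delta/C^2$. By continuity, $\cG$ maps into $M_n(\Q_\ell)$ and $\cN$ maps into $U_n(\Q_\ell)$. The $k$-th derived subgroup $\cN^{(k)}$ therefore acts by inner automorphisms on every $\fp_n(\pi)\otimes\Q_\ell$. By Lemma~\ref{lem: inner}, it consists of inner automorphisms of $\Delta$.

The closure of $\pi_a$ in $\Delta$ is an open characteristic subgroup with abelianization $H_1(\pi_a,\Z_\ell)$. So $\cG$ acts continuously on this module. Its image $\cG_a$ is a compact Zariski dense subgroup of $G_a(\Q_\ell)$. Let $\cN_a\subseteq\cG_a$ be the image of $\cN$; it is the kernel of $\cG_a\to\cG_0$. Inner automorphisms of $\Delta$ act on $H_1(\pi_a,\Z_\ell)$ through a finite group, so $\cN_a^{(k)}$ is finite. The Zariski closure of $\cN_a$ is thus a normal subgroup of $G_{a,\Q_\ell}$ with solvable identity component. As $G_a^\circ$ is semisimple, $\cN_a$ is finite. Hence the $\ell$-adic Lie groups $\cG_a$ and $\cG_0$ have the same dimension.

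It remains to note that $\dim\cG_a=\dim G_a$. By Zariski density, $\Lie(\cG_a)$ is an ideal of $\Lie(G_a)_{\Q_\ell}$. In the quotient of $G^\circ_{a,\Q_\ell}$ by the corresponding normal subgroup, the image of $\cG_a\cap G_a^\circ(\Q_\ell)$ is finite and Zariski dense. That quotient is therefore trivial. \qed

\section{Transcendence of nilpotent periods}

We return to the family $\cC\to S$ of \S\ref{subsec: chart}. Let $\gamma$ be a formal arc in $S$ over a field $k$ of characteristic zero, and put $s=\gamma(0)$. There is a unique horizontal isomorphism $\cV_{m,s}[\![t]\!]\cong\gamma^*\cV_m$ that is the identity at $t=0$. Transporting the Hodge filtration by it gives the \emph{period arc}
\[
 \Phi_m(\gamma)\in\Fl(\cV_{m,s})(k[\![t]\!]),
\]
where $\Fl$ is the flag variety of the appropriate type.

\subsection{A lemma of Ax type}

Ax--Schanuel theorems for variations of mixed Hodge structure were proved by Chiu \cite{Ch} and Gao--Klingler \cite{GK}. We need only a rough form, but for arcs that need not converge. The argument below goes back to Ax \cite{Ax}; its version for connections is due to Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

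\begin{lem}\label{lem: Ax}
Let $Z$ be an irreducible complex variety and let $\Theta$ be a rational $\End(V)$-valued $1$-form on $Z$ with $d\Theta+\Theta\wedge\Theta=0$. Suppose that $\Theta$ pulls back to zero along a Zariski dense formal arc in $Z$. Then there is a Lie subalgebra $\fh\subseteq\End(V)$ such that $\Theta(T_zZ)=\fh$ for all $z$ in a dense open subset of $Z$.
\end{lem}

\begin{proof}
The arc embeds $E=\C(Z)$ in $\C(\!(t)\!)$. View $\Theta$ as an $E$-linear map $\Der(E)\to\End(V)\otimes E$, with kernel $\mathcal K$ and image $\fh_E$. The derivation $d/dt\colon E\to\C(\!(t)\!)$ lies in $\mathcal K\otimes_E\C(\!(t)\!)$. An element of $E$ killed by $\mathcal K$ is therefore constant.

For $\xi,\eta\in\Der(E)$, the structure equation reads
\begin{equation}\label{eq: structure}
 \xi\,\Theta(\eta)-\eta\,\Theta(\xi)-\Theta([\xi,\eta])+[\Theta(\xi),\Theta(\eta)]=0.
\end{equation}
Taking $\xi\in\mathcal K$ shows that $\fh_E$ is stable under $\mathcal K$, acting on coefficients. So $\mathcal K$ kills the entries of the reduced echelon basis of $\fh_E$, and these entries are constant. Thus $\fh_E=\fh\otimes E$ for a subspace $\fh\subseteq\End(V)$. By \eqref{eq: structure}, $\fh$ is closed under brackets.
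\end{proof}

\subsection{Periods along a complex arc}

\begin{prop}\label{prop: transcendence}
Let $\gamma$ be a nonconstant formal arc in $S$ over $\C$. The dimension of the Zariski closure of $\Phi_m(\gamma)$ is unbounded as $m\to\infty$.
\end{prop}

\begin{proof}
Suppose that this dimension is at most $d$ for all $m$, and put $e=d+3g-3$. Let $B$ be the smooth locus of the Zariski closure of $\gamma$ in $S_\C$. It has positive dimension, and $S\to\mathcal M_g$ is quasi-finite, so the family over $B$ is not isotrivial. Let $M_m$ and $U_m$ be its monodromy groups, and put $\fu_m=\Lie(U_m)$. We will show that $\fu_m$ has derived length at most $2e+2$, contrary to Theorem~\ref{thm: monodromy}.

Fix $m$ and put $V=\cV_{m,\gamma(0)}$. Let $P$ be the variety of pairs $(s,\iota)$, where $s\in S_\C$ and $\iota\colon V\to\cV_{m,s}$ is a linear isomorphism. It carries the connection form $\Theta=\iota^{-1}\nabla\iota$ and the morphism
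\[
 f\colon P\to\Fl(V),\qquad f(s,\iota)=\iota^{-1}(F).
\]
Lift $\gamma$ horizontally to $P$, starting at the identity of $V$, and let $Z$ be the Zariski closure of the lift. The map $f$ takes the lift to $\Phi_m(\gamma)$, so $\dim f(Z)\leq d$. Lemma~\ref{lem: Ax} gives a Lie algebra $\fh$ and a smooth dense open $Z^\circ\subseteq Z$ on which $\Theta(T_zZ)=\fh$. We may assume that $Z^\circ$ maps into $B$. Fix $z=(s,\iota)\in Z^\circ$, take $s$ as base point of $B$, and identify $V$ with $\cV_{m,s}$ by $\iota$.

The vectors of $T_zZ$ killed by both $df$ and the projection to $T_sS_\C$ form a subspace of codimension at most $e$. Such a vector is vertical, and its image under $\Theta$ preserves the Hodge flag. Hence
\begin{equation}\label{eq: codimension}
 \dim\ \fh/(\fh\cap F^0\End V)\leq e.
\end{equation}

On $Z^\circ$ the bundle $\cV_m$ is trivial, with connection $d+\Theta$. Its monodromy therefore lies in the connected Lie subgroup of $\GL(V)$ with Lie algebra $\fh$. The algebraic hull of $\fh$ has derived algebra $[\fh,\fh]$ \cite[Corollary 7.9]{Bo}. Since $Z^\circ\to B$ is dominant, the image of $\pi_1(Z^\circ)$ has finite index in $\pi_1(B)$. Moreover, the monodromy acts on $V$ through the adjoint representation of the outer automorphism group. It follows that
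\[
 \fn:=\ad[\fu_m,\fu_m]\otimes\C\ \subseteq\ \fh .
\]
The subspace $\fn$ lies in $W_{-1}\End V$ and is stable under complex conjugation. By \eqref{eq: codimension}, both $\fn\cap F^0$ and $\fn\cap\overline{F^0}$ have codimension at most $e$ in $\fn$. In a mixed Hodge structure we have $F^0\cap\overline{F^0}\cap W_{-1}=0$. Thus $\dim\fn\leq2e$. As $\fn$ is nilpotent and the kernel of $\ad$ is central, $\fu_m$ has derived length at most $2e+2$.
\end{proof}

\subsection{A uniform bound}

Let $k$ be a field of characteristic zero and let $s\in S(k)$.

\begin{defn}
A pair $(A,N)$ of endomorphisms of $\cV_{m,s}$ is \emph{rigid} if no nonzero element of $W_{-1}\End(\cV_{m,s})$ commutes with both $A$ and $N$. For such a pair, let $H_{A,N}$ be the algebraic group of pairs $(c,h)$, where
\begin{itemize}
\item $h$ is a graded Lie algebra automorphism of $\gr\cP_{m,s}$;
\item $c$ is an automorphism of $\cV_{m,s}$ that preserves $W$ and commutes with $A$ and $N$;
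\item $\gr^Wc$ is induced by $h$ through \eqref{eq: graded}.
\end{itemize}
This group acts on $\Fl(\cV_{m,s})$ through $c$.
\end{defn}

By rigidity, $c$ is determined by $h$. In turn, $h$ is determined by its action in degree one. Hence, for every $m$,
\begin{equation}\label{eq: small group}
 \dim H_{A,N}\leq4g^2.
\end{equation}

\begin{defn}
A formal arc $\gamma$ in $S$ over $k$, with $s=\gamma(0)$, is \emph{$n$-degenerate} if $\gamma'(0)\neq0$ and, for each $m\leq n$, there are a rigid pair $(A,N)$ on $\cV_{m,s}$ and a point $x\in H_{A,N}(k[\![t]\!])$ with $\Phi_m(\gamma)=x\cdot F_s$.
\end{defn}

\begin{prop}\label{prop: uniform}
There is an integer $n(g)\geq4$ such that $S$ has no $n(g)$-degenerate arc over any field of characteristic zero.
\end{prop}

\begin{proof}
Otherwise, for every $n$ there is an $n$-degenerate arc $\gamma_n$ over a field $k_n$. Let $k$ be the ultraproduct of the $k_n$ for a nonprincipal ultrafilter. Passing to classes of coefficients defines a ring homomorphism $\prod k_n[\![t]\!]\to k[\![t]\!]$ that commutes with $d/dt$. Since $S$ is affine of finite type, the $\gamma_n$ give an arc $\gamma$ over $k$ with $\gamma'(0)\neq0$.

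Fix $m$. For each $n\geq m$ we have data $(A_n,N_n,x_n)$ at level $m$. Cover $S_\Q$ by finitely many affine open sets on which the bundles of level $m$ and their filtrations are trivial. One of them contains $\gamma_n(0)$ for a set of $n$ belonging to the ultrafilter. In this chart, the conditions on $x_n$ are polynomial equations over $\Q$ in the entries of $A_n,N_n$ and the coefficients of $\gamma_n,x_n$. Rigidity is the nonvanishing of one of finitely many minors. All these conditions pass to the ultraproduct. Hence $\gamma$ is $n$-degenerate for every $n$.

The arc $\gamma$ and the data at all levels are defined over a countable subfield of $k$, which we embed in $\C$. Each $\Phi_m(\gamma)$ then lies in an orbit, of dimension at most $4g^2$ by \eqref{eq: small group}. This contradicts Proposition~\ref{prop: transcendence}.
\end{proof}

\section{Proof of the main theorems}

From now on, $n(g)$ is the integer of Proposition~\ref{prop: uniform}.

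\subsection{Discreteness in moduli}

Let $V$ be a de Rham representation of $G_K$. Through $D_{\mathrm{pst}}$, the space $D_{\dR}(V)\otimes_K\overline K$ is a Weil--Deligne representation. After fixing a Frobenius element of the Weil group, we obtain on it two linear operators, the Frobenius $A$ and the monodromy $N$. They are functorial in $V$. We use two known facts about them.

\begin{thm}[Shimizu \cite{Sh}; see \cite{Be,BS} for this formulation]\label{thm: Shimizu}
Let $\mathbb L$ be a de Rham $\Z_p$-local system on a smooth rigid variety over $K$, and let $s_0$ be a $K$-point. There is a closed polydisc $D$ around $s_0$ on which $D_{\dR}(\mathbb L)$ has a horizontal basis, and such that parallel transport from any $s\in D(K)$ to $s_0$ commutes with $A$ and $N$.
\end{thm}

A Weil--Deligne representation is \emph{pure of weight $w$} if its Frobenius eigenvalues are Weil numbers and, for each $j\geq0$, $N^j$ maps the part of weight $w+j$ isomorphically onto the part of weight $w-j$. A filtered one is \emph{mixed} if $\gr^W_w$ is pure of weight $w$ for all $w$.

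\begin{thm}[Betts--Litt \cite{BL}]\label{thm: mixed}
For a pointed curve $Y$ over $K$, the Weil--Deligne representation attached to $\fp_m(Y)$ is mixed for the filtration $W$. Mixed representations are stable under tensor products, duals, kernels and cokernels.
\end{thm}

\begin{lem}\label{lem: rigid}
For $s\in S(K)$, the Frobenius and monodromy form a rigid pair on $\cV_{m,s}\otimes\overline K$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm: mixed}, the graded pieces of $W_{-1}\End(\cV_{m,s})\otimes\overline K$ are pure of negative weight. In a pure representation of weight $w$, the Frobenius weights on $\ker N$ are at most $w$. So these pieces contain no nonzero vector fixed by Frobenius and killed by $N$.
\end{proof}

\begin{prop}\label{prop: discrete}
Let $\Sigma\subseteq S(K)$. Suppose that for any $s,s'\in\Sigma$ there is an outer equivariant isomorphism $\fp_{n(g)}(\cC_s)\cong\fp_{n(g)}(\cC_{s'})$. Then $\Sigma$ has no accumulation point in $S(K)$.
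\end{prop}

\begin{proof}
Suppose that $s_0$ is an accumulation point. Choose a polydisc $D$ around $s_0$ such that Theorem~\ref{thm: Shimizu} applies to the local systems of Proposition~\ref{prop: realizations}(2) for all $m\leq n(g)$. Parallel transport identifies all fibres of $\cP_m$ over $D$ as Lie algebras, and all fibres of $\cV_m$ compatibly with $W$. At $K$-points it respects $A$ and $N$. We obtain rigid analytic period maps
\[
 \Phi_m\colon D\to\Fl(\cV_{m,s_0})^{\mathrm{an}}.
\]
Let $H_m$ be the group attached to the rigid pair of Lemma~\ref{lem: rigid} at $s_0$. All the $H_m$ are defined over a finite extension $K_1$ of $K$.

Let $s,s'\in\Sigma\cap D$, and let $\phi\colon\fp_m(\cC_s)\to\fp_m(\cC_{s'})$ be an outer equivariant isomorphism. Inner automorphisms act trivially on $\fo(\fp_m)$ and on $\gr\fp_m$, so $\fo(\phi)$ and $\gr\phi$ are $G_K$-equivariant. Put
\[
 c=D_{\dR}(\fo(\phi)),\qquad h=D_{\dR}(\gr\phi).
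\]
By functoriality, $(c,h)$ is a point of $H_m$, and $c$ carries $\Phi_m(s)$ to $\Phi_m(s')$. Thus $\Phi_m(\Sigma\cap D)$ lies in a single $H_m$-orbit $O_m$.

Let $T=\bigcap_{m\leq n(g)}\Phi_m^{-1}(O_m)$, with its reduced structure. It is Zariski locally closed in the affinoid $D_{K_1}$ and has infinitely many points, so it has positive dimension. After enlarging $K_1$, choose a smooth $K_1$-point $s$ on a component of positive dimension, and a formal arc $\gamma$ in $T$ with $\gamma(0)=s$ and $\gamma'(0)\neq0$. The orbit map $H_m\to O_m$ at $\Phi_m(s)$ is smooth, so $\Phi_m\circ\gamma$ lifts to $H_m(K_1[\![t]\!])$. Transporting the rigid pairs from $s_0$ to $s$, we find that $\gamma$ is $n(g)$-degenerate. This contradicts Proposition~\ref{prop: uniform}.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm: general}]
(1) Every $Y$ in question has genus $g$. It acquires stable reduction over an extension of $K$ of degree bounded in terms of $g$. The resulting integral point of $\overline{\mathcal M}_g$ lifts to $\overline S$ after a further unramified extension of bounded degree. As $K$ has only finitely many extensions of each degree, there is one finite extension $K'/K$ such that every $Y_{K'}$ is the generic fibre of the stable curve at some point $y\in\overline S(\cO_{K'})$.

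The number $\delta(Y)$ is the valuation at $y$ of a local equation of the boundary divisor. So the condition $\delta(Y)\leq\delta$ defines a closed subset of the compact space $\overline S(\cO_{K'})$, contained in $S(K')$. By Proposition~\ref{prop: discrete} over $K'$, only finitely many points $y$ occur. Finally, a curve has only finitely many $K$-forms split by $K'$, since its automorphism group is finite.

(2) For a curve $Y$, let $I_n(Y)$ be the set of outer equivariant isomorphisms $\Delta_{X,n}\to\Delta_{Y,n}$. These sets are compact and form a projective system. If all of them are nonempty, an element of the limit is an isomorphism $\Delta_X\to\Delta_Y$. It is outer equivariant, because an automorphism of $\Delta_Y$ that is inner on each $\Delta_{Y,n}$ is inner, again by compactness. In that case $Y\cong X$ by Theorem~\ref{thm: Mochizuki}.

By (1), only finitely many $Y$ with $\delta(Y)\leq\delta$ have $I_{n(g)}(Y)\neq\emptyset$. For each of them that is not isomorphic to $X$, the set $I_n(Y)$ is empty for large $n$. It suffices to take one $n\geq n(g)$ that works for all of them.
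\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm: exact} and~\ref{thm: uniform}]
Let $X$ have potentially good reduction, and suppose that there is an outer equivariant isomorphism $\fp_4(X)\cong\fp_4(Y)$. We claim that $\delta(Y)=0$. After a finite extension of $K$, we may assume that both curves have rational points, that $X$ has good reduction, and that $Y$ has a strictly semistable model.

The algebra $(\Z_p[\![\Delta_Y]\!]/I^5)[\frac1p]$ is the quotient of the enveloping algebra of $\fp_4(Y)$ by the fifth power of its augmentation ideal, and likewise for $X$. Inner automorphisms act trivially on $\HH_0$. So the representations attached to $X$ and $Y$ in Theorem~\ref{thm: Duan} are isomorphic. Applying that theorem first to $X$ and then to $Y$ proves the claim.

Since $n(g)\geq4$, both theorems now follow from Theorem~\ref{thm: general} with $\delta=0$.
\end{proof}

\subsection{Failure in nilpotency class one}\label{subsec: failure}

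The Tate module does not suffice, even up to finite ambiguity.

\begin{example}
Let $p$ be odd, and let $X_0$ be an ordinary curve of genus $2$ over the residue field of $K$, with Jacobian $J_0$. In genus $2$, deformations of $X_0$ are the same as deformations of $J_0$ with its principal polarization. By Serre--Tate theory they are parametrized by a formal torus $\mathbb T$ of dimension $3$.

For $u\in\Z_p^\times$, multiplication by $u$ on $\mathbb T$ is induced by an automorphism of $J_0[p^\infty]$ that is a scalar on the multiplicative part and the identity on the \'etale part. Choose a non-torsion point $x\in\mathbb T(\cO_K)$. The points $ux$ are pairwise distinct, and the Jacobians of the corresponding curves have isomorphic $p$-divisible groups. Each isomorphism class of curves occurs at most $|\Aut(X_0)|$ times among them. We obtain uncountably many curves over $K$ with good reduction whose Galois modules $\Delta_{X,1}$ are all isomorphic.
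\end{example}

\begin{thebibliography}{BCFN}

\bibitem[AIK]{AIK} F. Andreatta, A. Iovita and M. Kim, \emph{A $p$-adic nonabelian criterion for good reduction of curves}, Duke Math. J. 164 (2015).

\bibitem[Ax]{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).

\bibitem[Be]{Be} L. A. Betts, \emph{Local constancy of pro-unipotent Kummer maps}, Proc. Lond. Math. Soc. 127 (2023).

\bibitem[BL]{BL} L. A. Betts and D. Litt, \emph{Semisimplicity of the Frobenius action on $\pi_1$}, in: $p$-adic Hodge theory, singular varieties, and non-abelian aspects, Simons Symposia, Springer, 2023.

\bibitem[BS]{BS} L. A. Betts and J. Stix, \emph{Galois sections and $p$-adic period mappings}, Ann. of Math. 201 (2025).

\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem[Bo]{Bo} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

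\bibitem[CDPS]{CDPS} B. Chiarellotto, V. Di Proietto and A. Shiho, \emph{Comparison of relatively unipotent log de Rham fundamental groups}, Mem. Amer. Math. Soc. 288 (2023).

\bibitem[Ch]{Ch} K. C. T. Chiu, \emph{Ax--Schanuel for variations of mixed Hodge structures}, arXiv:2101.10968.

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Du]{Du} Z. Duan, \emph{Rigidity of good reduction in families of curves}, arXiv:2611.35923.

\bibitem[GK]{GK} Z. Gao and B. Klingler, \emph{The Ax--Schanuel conjecture for variations of mixed Hodge structures}, Math. Ann. 388 (2024).

\bibitem[Ha]{Ha} R. Hain, \emph{The geometry of the mixed Hodge structure on the fundamental group}, Proc. Sympos. Pure Math. 46, Part 2 (1987).

\bibitem[La]{La} J. Labute, \emph{On the descending central series of groups with a single defining relation}, J. Algebra 14 (1970).

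\bibitem[LL]{LL} A. Landesman and D. Litt, \emph{Big monodromy for higher Prym representations}, arXiv:2401.13906.

\bibitem[LV]{LV} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem[LZ]{LZ} R. Liu and X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

\bibitem[Mo]{Mo} S. Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999).

\bibitem[NA]{NA} V. Navarro Aznar, \emph{Sur la connexion de Gauss--Manin en homotopie rationnelle}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).

\bibitem[Pu]{Pu} M. Pulte, \emph{The fundamental group of a Riemann surface: mixed Hodge structures and algebraic cycles}, Duke Math. J. 57 (1988).

\bibitem[Sc]{Sc} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

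\bibitem[Sh]{Sh} K. Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. 158 (2022).

\bibitem[Wo]{Wo} Z. Wojtkowiak, \emph{Cosimplicial objects in algebraic geometry}, in: Algebraic $K$-theory and algebraic topology, Kluwer, 1993.

\bibitem[Ya]{Ya} N. Yamaguchi, \emph{The geometrically $m$-step solvable Grothendieck conjecture for affine hyperbolic curves over finitely generated fields}, J. Lond. Math. Soc. 109 (2024).

\end{thebibliography}

\end{document}
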